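\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\bL}{\mathbf L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\Gnc}{G_{\mathrm{nc}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\WF}{\operatorname{WF}}

\title{The Katok--Katok conjecture for twisted Weyl chamber flows}
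\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A.~Katok and S.~Katok conjectured that a smooth function is a top-degree coboundary for a standard Anosov action of $\R^d$ as soon as it integrates to zero over every compact orbit. We treat twisted Weyl chamber flows, which live on torus bundles over compact arithmetic quotients of a simple Lie group of higher rank. We show that the conjecture for such a flow is equivalent to the conjecture for its base. We prove it outright for congruence lattices in real groups of types $\mathsf B_n$, $\mathsf C_n$, $\mathsf G_2$, $\mathsf F_4$, $\mathsf E_7$, $\mathsf E_8$, and for some lattices of types $\mathsf A_n$ and $\mathsf D_n$. The fibres may be nilmanifolds, and the action on them may be only partially hyperbolic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

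For a transitive Anosov flow, closed orbits carry all the obstructions to the cohomological equation. This is Liv\v sic's theorem \cite{Liv}, whose smooth version is due to de la Llave--Marco--Moriy\'on \cite{LMM}. Now let $\R^d$ act on a closed manifold $X$, with generating vector fields $\partial_1,\dots,\partial_d$. Its smooth cohomology is the Lie algebra cohomology of $\R^d$ with values in $C^\infty(X)$. In degree $d$, a cocycle is a function $f$, and it is a \emph{coboundary} when
\[
f=\partial_1g_1+\dots+\partial_dg_d\quad\text{for some }g_1,\dots,g_d\text{ in }C^\infty(X).
\]
A.~Katok and S.~Katok \cite{KK95} conjectured that the standard Anosov actions of \cite{KS94} satisfy the following (see also \cite{Ram13a,Ram13b}):
\begin{enumerate}
\item[(I)] in degrees $1,\dots,d-1$, every smooth cocycle is smoothly cohomologous to a constant one,
\item[(II)] a smooth function whose integral over every compact orbit vanishes is a coboundary.
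\end{enumerate}
Katok--Spatzier \cite{KS94} proved (I) in degree $1$. In higher degrees, the literature divides according to the three kinds of standard actions:
\begin{itemize}
\item \emph{automorphisms of tori and nilmanifolds}: for tori, Katok--Katok \cite{KK95,KK05} proved (I) and (II), using work of Veech \cite{Vee},
\item \emph{Weyl chamber flows}: for quotients of $\SL_2(\R)^d$ and of some other products of rank one groups, Ram\'irez \cite{Ram13a,Ram13b} proved (I), and proved (II) with compact orbits replaced by the larger class of all invariant distributions,
\item \emph{twisted Weyl chamber flows}: here we know of no published result beyond degree $1$.
\end{itemize}
Our subject is assertion (II) for the third kind. The usual proof of Liv\v sic's theorem closes up a long orbit segment. That argument does not extend to (II), because closing up an orbit in one direction gives no control over the size of the resulting compact $d$-dimensional orbit.

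Let $\bG$ be a simply connected, almost $\Q$-simple, anisotropic group over $\Q$. Assume that $G=\bG(\R)$ is the product of a compact group and an almost simple group $\Gnc$ of real rank $d\geq2$. Let $\bG$ act on a unipotent group $\bU$ over $\Q$, fixing no nonzero vector in its Lie algebra. Choose a torsion-free arithmetic subgroup $\Gamma$ of $\bG(\Q)$ and an arithmetic subgroup $U_\Z$ of $\bU(\Q)$ that it normalizes. Write $A\cong\R^d$ for the neutral component of a maximal split torus of $G$, and write $MA$ for its centralizer, with $M$ compact. Then $A$ acts on the right on
\[
X=(U_\Z\rtimes\Gamma)\backslash(\bU(\R)\rtimes G)/M\qquad\text{and}\qquad X^\flat=\Gamma\backslash G/M.
\]
The action on $X^\flat$ is the \emph{Weyl chamber flow}, and the action on the nilmanifold bundle $X\to X^\flat$ is a \emph{twisted Weyl chamber flow}. It is Anosov exactly when $A$ fixes no nonzero vector in the Lie algebra of $\bU(\R)$. The standard examples have $\bU$ abelian and are Anosov, but we need neither condition.

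Write $\bG=\Res_{k/\Q}\bG'$, where $\bG'$ is absolutely almost simple over a number field $k$.

\begin{thmx}\label{thmA}
Assume that
\begin{enumerate}
\item $\Gamma$ is a congruence subgroup,
\item $k$ is totally real, and $\bG'$ is of type $\mathsf B_n$, $\mathsf C_n$, $\mathsf G_2$, $\mathsf F_4$, $\mathsf E_7$ or $\mathsf E_8$, or is an inner form of type $\mathsf D_{2n}$, or is the special unitary group of a Hermitian form over a CM quadratic extension of $k$.
\end{enumerate}
Then the action of $A$ on $X$ satisfies \textup{(I)} and \textup{(II)}. In particular, the invariant measures on compact orbits span a weak-$*$ dense subspace of the invariant distributions on $X$.
\end{thmx}

\begin{example}
Take $\bG'$ of type $\mathsf C_d$ with $\Gnc=\operatorname{Sp}_{2d}(\R)$. The tensor product of the standard representations of the simple factors of $\bG(\mathbb C)$ has a multiple $\bU$ that is defined over $\Q$. Its weights under $A$ are nonzero. So $X$ is a torus bundle with an Anosov action, and Theorem~\ref{thmA} applies to it.
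\end{example}

\begin{remark}
We do not prove (II) for every $\bG$. For instance, assumption (2) excludes $\Gnc=\SL_n(\R)$. Assumptions (1) and (2) are only used on the base $X^\flat$. The next two theorems hold without them.
\end{remark}

The proof begins along the fibres. For $f$ in $C^\infty(X)$, write $f^\flat$ for its average over the fibres of $X\to X^\flat$.

\begin{thmx}\label{thmB}
Let $f$ in $C^\infty(X)$ have integral zero over every compact orbit. Then $f-f^\flat$ is a coboundary, and $f^\flat$ has integral zero over every compact orbit in $X^\flat$. Consequently, \textup{(II)} holds for $X$ if and only if it holds for $X^\flat$.
\end{thmx}

To prove Theorem~\ref{thmB}, we expand $f$ along the centre of $\bU$ and integrate each nonconstant Fourier coefficient over $A$. Above a compact orbit in the base, this integral is a limit of linear combinations of integrals of $f$ over compact orbits, so it vanishes. This step adapts the argument for a single torus in \cite{Vee,KK95}. Above a general orbit in the base, the fibres never return to themselves and that argument is unavailable. However, the integral is continuous on an open set of full measure, so it vanishes there too. Its singularities on the complement are only logarithmic, which lets us conclude that $f-f^\flat$ has asymptotic variance zero.

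Next, we must pass from this $L^2$ statement to a smooth solution. Write $\fa$ for the Lie algebra of $A$, and write $f^t(x)=f(x\exp t)$ for $t$ in $\fa$.

\begin{thmx}\label{thmC}
A function $f$ in $C^\infty(X)$ of mean zero is a coboundary if and only if $\int_\fa\langle f^t,f\rangle\,dt=0$. Moreover, \textup{(I)} holds for $X$.
\end{thmx}

For Anosov flows, the corresponding criterion is part of work of Guillarmou \cite{Gui}, and Koszul complexes of distributions with controlled wavefront set were brought to Anosov actions in \cite{GGHW}. We integrate $f^t$ over cones in $\fa$, obtaining distributions that are each smooth in some directions, and we glue them with a \v Cech complex. The only obstruction to gluing comes from the fundamental class of the unit sphere in $\fa$, and it equals $\int_\fa f^t\,dt$.

Finally, we treat the base. Under assumption (2), $\bG$ contains a product of $d$ quaternionic groups, so $X^\flat$ receives maps from products of $d$ unit tangent bundles of hyperbolic surfaces. On these products, the classical Liv\v sic theorem forces the variance to vanish. Following Burger--Sarnak \cite{BS}, we spread the products over $X^\flat$ using Hecke operators. The uniform spectral gap of congruence surfaces shows that the variance still vanishes in the limit.

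\subsection*{Outline}
Section~\ref{s:flows} sets up Fourier coefficients and the variance. Theorem~\ref{thmC} is proved in \S\ref{s:variance}, and Theorem~\ref{thmB} in \S\ref{s:fibres}. In \S\ref{s:base} we prove (II) on the base and deduce Theorem~\ref{thmA}.

\subsection*{Notation}
Real points of algebraic groups are denoted by the corresponding light letters. We write $e(x)=e^{2\pi ix}$, and we fix a Euclidean norm on $\fa$. Compact homogeneous spaces carry their invariant probability measures, and $H^r$ denotes the $L^2$ Sobolev space of order $r$.

\section{Twisted Weyl chamber flows}\label{s:flows}
This section collects the estimates that we use throughout: the decay of Fourier coefficients along $A$, and exponential mixing.

\subsection{Coordinates}
Write $Y=(U_\Z\rtimes\Gamma)\backslash(U\rtimes G)$ and $Y^\flat=\Gamma\backslash G$. Both are compact, since $\bG$ is anisotropic. The group $G$ is connected, and $\bG(\Q)$ is dense in it. We identify functions on $X$ and $X^\flat$ with $M$-invariant functions on $Y$ and $Y^\flat$.

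Write $(u,g)$ for the element $ug$ of $U\rtimes G$, and write $g(u)=gug^{-1}$. A function on $Y$ is a function on $U\times G$ satisfying
\[
f(n\gamma(u),\gamma g)=f(u,g)\quad\text{for all }n\text{ in }U_\Z\text{ and }\gamma\text{ in }\Gamma,
\]
and $G$ acts by right translation in the second variable.

Decompose the Lie algebra of $U\rtimes G$ into weight spaces $\fh_\alpha$ for $\fa$, allowing $\alpha=0$. Viewing $Z$ in $\fh_\alpha$ as a vector field on $Y$, we have
\begin{equation}\label{eq:weights}
Z^n(f^t)=e^{-n\alpha(t)}(Z^nf)^t.
\end{equation}

\subsection{Fourier coefficients}\label{ss:fourier}
In this subsection, assume that $\bU\neq1$. Write $\mathbf W$ for its centre, which is a representation of $\bG$. Write $W_\Z=U_\Z\cap W$, and write $\Xi\subseteq W^*$ for the dual lattice. The group $G$ acts on $W^*$ on the right by composition. For $\xi$ in $\Xi$ and $f$ in $C^\infty(Y)$, put
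\[
f_\xi(u,g)=\int_{W_\Z\backslash W}f(wu,g)\,e(-\xi(w))\,dw.
\]
Then $f_\xi$ is left $U_\Z$-invariant in $u$, and a change of variables gives
\begin{equation}\label{eq:transform}
f_\xi(\gamma(u),\gamma g)=f_{\xi\gamma}(u,g)\quad\text{for all }\gamma\text{ in }\Gamma.
\end{equation}
The constant term $f_0$ is a function on the space attached to $\bU/\mathbf W$, which satisfies the same hypotheses as $\bU$.

Fix an $M$-invariant Euclidean norm on $W^*$ for which the weight spaces of $A$ are orthogonal. For $Z$ in the Lie algebra of $W$, we have $(Zf)_\xi(u,g)=2\pi i\,(\xi g)(Z)f_\xi(u,g)$. All derivatives of $f$ are bounded, so
\begin{equation}\label{eq:decay}
|f_\xi(u,g)|\leq C_n(1+\|\xi g\|)^{-n}\quad\text{for every }n,
\end{equation}
where $C_n$ depends only on $f$ and $n$.

\begin{lemma}\label{lem:escape}
Let $\xi$ in $\Xi$ be nonzero. There exist $c>0$ and a continuous function $\rho_\xi:G\to[0,\infty)$ such that
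\begin{enumerate}
\item $\|\xi g\exp t\|\geq\rho_\xi(g)e^{c|t|}$ for all $g$ in $G$ and $t$ in $\fa$,
\item the open set $G_\xi=\{\rho_\xi>0\}$ is dense and has full measure,
\item $|\log\rho_\xi|^d$ is locally integrable.
\end{enumerate}
\end{lemma}
\begin{proof}
The smallest $\Q$-subgroup of $\bG$ containing $\Gnc$ is normal, so it equals $\bG$. Since $\xi$ is rational and $\bG$ fixes no nonzero vector of $W^*$, it follows that $\Gnc$ does not fix $\xi$. Let $S$ be the set of weights of $A$ on the span of $\xi G$. Then $S$ contains a nonzero weight and is stable under the Weyl group, which acts irreducibly on $\fa$. Hence $\max_{\chi\in S}\chi(t)\geq c|t|$ for some $c>0$.

Put $\rho_\xi(g)=\min_{\chi\in S}\|(\xi g)_\chi\|$, where $(-)_\chi$ denotes the component of weight $\chi$. Part (1) is then immediate. For $\chi$ in $S$, the function $\|(\xi g)_\chi\|^2$ is real analytic and not identically zero on the connected manifold $G$. The zero set of such a function is null, and its logarithm is locally in $L^p$ for all finite $p$. This gives parts (2) and (3).
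\end{proof}

\begin{corollary}\label{cor:integral}
For nonzero $\xi$, the integral
\[
D_\xi(u,g)=\int_\fa f_\xi(u,g\exp t)\,dt
\]
converges absolutely and is continuous on $U\times G_\xi$. The corresponding integral of $|f_\xi|$ is $O\big(1+|\log\rho_\xi(g)|^d\big)$, uniformly in $u$.
\end{corollary}
\begin{proof}
By \eqref{eq:decay} and Lemma~\ref{lem:escape}, the integrand is $O\big((1+\rho_\xi(g)e^{c|t|})^{-1}\big)$.
\end{proof}

\subsection{Mixing and variance}
\begin{prop}\label{prop:mixing}
There exist $r,\eta,C>0$ such that, for all $f$ in $C^\infty(Y)$ of mean zero and all $t$ in $\fa$,
\[
\|f^t\|_{H^{-r}}\leq Ce^{-\eta|t|}\|f\|_{H^r}.
\]
\end{prop}
\begin{proof}
Since $\Gnc$ is almost simple of real rank at least $2$, the matrix coefficients of smooth vectors decay exponentially, in terms of a fixed Sobolev norm, in every unitary representation without invariant vectors \cite{Cow}, \cite{CHH}, \cite[\S3]{KS94}. So it suffices to show that every $\Gnc$-invariant $f$ in $L^2(Y)$ is constant.

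When $\bU=1$, this holds because $\Gamma\Gnc$ is dense in $G$. Otherwise, let $\Gamma$ act on $G\times(\Xi-\{0\})$ by $(g,\xi)\mapsto(\gamma g,\xi\gamma^{-1})$. By \eqref{eq:transform}, the density $\int_{U_\Z\backslash U}|f_\xi(u,g)|^2\,du$ defines a finite $A$-invariant measure on the quotient. By Lemma~\ref{lem:escape}, the function $\|\xi g\|$ tends to infinity along almost every orbit of $A$. Poincar\'e recurrence then forces the measure to be zero. Thus $f=f_0$, and we conclude by induction on $\dim\bU$.
\end{proof}

For smooth $f$ of mean zero, we can therefore define
\[
\Pi f=\int_\fa f^t\,dt\in H^{-r}(Y)\qquad\text{and}\qquad B(f,h)=\langle\Pi f,h\rangle.
\]
The form $B$ is Hermitian on smooth functions of mean zero. It is positive semidefinite, since dominated convergence gives
\[
B(f,f)=\lim_{R\to\infty}\frac1{\operatorname{vol}\{|t|\leq R\}}\Big\|\int_{|t|\leq R}f^t\,dt\Big\|_{L^2}^2.
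\]
By Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:CS}
B(f,f)=0\quad\text{if and only if}\quad\Pi f=0.
\end{equation}

\section{From variance to coboundaries}\label{s:variance}
In this section, we prove Theorem~\ref{thmC}. We first build primitives that are smooth only in certain directions, and then we glue them.

\subsection{The Koszul complex}
For $v$ in $\fa$, write $\partial_v$ for the associated vector field on $Y$. For any $\fa$-stable space $E$ of distributions on $Y$, put $\cK_j(E)=\bigwedge^j\fa\otimes E$, with differential
\[
\partial(v_1\wedge\dots\wedge v_j\otimes h)=\sum_i(-1)^{i-1}v_1\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_j\otimes\partial_{v_i}h.
\]
A volume form on $\fa$ identifies $\cK_j$ with the cochains of degree $d-j$, compatibly with the differentials up to sign.

\begin{theorem}\label{thm:primitive}
Let $z$ in $\cK_j(C^\infty(Y))$ be a cycle whose coefficients have mean zero. If $j=0$, assume that $\Pi z=0$. Then $z=\partial b$ for some $b$ in $\cK_{j+1}(C^\infty(Y))$.
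\end{theorem}

We fix such a $z$ until the end of its proof.

\subsection{Integrals over cones}
The weights $\alpha$ span $\fa^*$. Hence the kernels of the nonzero ones cut $\fa$ into pointed polyhedral cones, which give a cell decomposition of the unit sphere $S^{d-1}$. Write $\cC_k$ for the group of integral chains of oriented $k$-dimensional closed cones of this decomposition, with the usual boundary map. In particular, $\cC_0$ is generated by the origin. Then $\cC_\bullet$ is the augmented cellular complex of $S^{d-1}$, shifted by one. Its cycles of degree $d$ are the multiples of the class $[\fa]$, the sum of the $d$-dimensional cones with a common orientation.

For an oriented $k$-dimensional cone $\sigma$, write $\nu_\sigma$ in $\bigwedge^k\fa$ for the positive unit $k$-vector of its span. Using Proposition~\ref{prop:mixing}, define
\[
c(\sigma)=\int_\sigma\nu_\sigma\wedge z^t\,dt\in\cK_{j+k}(H^{-r}),
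\]
with $c(\{0\})=z$, and extend $c$ linearly to $\cC_\bullet$.

Trivialize $T^*Y$ by invariant vector fields, and write $O_\alpha\subseteq T^*Y-0$ for the open conic set of covectors that are nonzero on $\fh_\alpha$. The $O_\alpha$ cover $T^*Y-0$.

\begin{lemma}\label{lem:cones}\hfill
\begin{enumerate}
\item We have $\partial c(\sigma)=c(\partial\sigma)$.
\item We have $c([\fa])=0$.
\item If $\alpha\geq0$ on $\sigma$, then the wavefront set of $c(\sigma)$ does not meet $O_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\nu_\sigma=v_1\wedge\dots\wedge v_k$ with the $v_i$ orthonormal. Since $\partial z=0$, we have
\[
\partial(\nu_\sigma\wedge z^t)=\sum_i(-1)^{i-1}v_1\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_k\wedge\partial_{v_i}z^t,
\]
and $\partial_{v_i}z^t$ is the derivative of $t\mapsto z^t$ in the direction $v_i$. This map and its derivatives decay exponentially in $H^{-r}$, so part (1) follows from the divergence theorem on $\sigma$.

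For part (2), $c([\fa])$ lies in $\cK_{j+d}$, which is zero when $j\geq1$. When $j=0$, it is a $d$-vector times $\Pi z=0$.

For part (3), let $Z$ be in $\fh_\alpha$. By \eqref{eq:weights} and Proposition~\ref{prop:mixing} applied to $Z^nz$, the distribution $Z^nc(\sigma)$ lies in $H^{-r}$ for every $n$. By microlocal elliptic regularity \cite[\S18.1]{Hor}, $c(\sigma)$ is microlocally in $H^{n-r}$ wherever the symbol of $Z$ is nonzero. Now let $n$ and $Z$ vary.
\end{proof}

Let $I=(\alpha_1,\dots,\alpha_k)$ be an ordered tuple of weights, with repetitions allowed. Write $I_i$ for the tuple obtained by deleting $\alpha_i$. For $k\geq1$, write $\cC^I_\bullet\subseteq\cC_\bullet$ for the subcomplex generated by the cones on which at least one $\alpha_i$ is nonnegative.

\begin{lemma}\label{lem:carrier}
There exist chains $\tau_I$ in $\cC^I_k$, for all tuples $I$ of length $1\leq k\leq d$, such that
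\[
\partial\tau_I=\sum_i(-1)^{i-1}\tau_{I_i},\qquad\text{where }\tau_\emptyset=\{0\}.
\]
\end{lemma}
\begin{proof}
The complex $\cC^I_\bullet$ computes the shifted reduced homology of the union $\Sigma_I$ of the sets $\{\alpha_i\geq0\}$ in $S^{d-1}$. If $\Sigma_I$ is not the whole sphere, choose $v$ with $\alpha_i(v)<0$ for all $i$. For $x$ in $\Sigma_I$ and $0<s\leq1$, some $\alpha_i$ is positive on $(1-s)x-sv$. So $\Sigma_I$ contracts to the direction of $-v$. In either case, $\cC^I_\bullet$ has no homology in degrees less than $d$.

We now construct $\tau_I$ by induction on $k$. The right hand side of the desired identity is a cycle of degree $k-1<d$ in $\cC^I_\bullet$, so it is a boundary there.
\end{proof}

\subsection{Gluing}
Write $\cD_I$ for the space of distributions on $Y$ whose wavefront set avoids $O_I=\bigcap_iO_{\alpha_i}$, and put $\cD_\emptyset=C^\infty(Y)$. These spaces are $\fa$-stable, and $\cD_{I_i}\subseteq\cD_I$. Let $\check C^k$ be the product of the $\cD_I$ over tuples of length $k$, and define $\delta:\check C^{k-1}\to\check C^k$ by
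\[
(\delta b)_I=\sum_i(-1)^{i-1}b_{I_i}.
\]

\begin{lemma}\label{lem:cech}
The sequence $0\to\check C^0\to\check C^1\to\check C^2\to\cdots$ is exact.
\end{lemma}
\begin{proof}
Choose pseudodifferential operators $\chi_\alpha$ of order zero, with $\WF(\chi_\alpha)\subseteq O_\alpha$, whose sum is the identity. Put $(sb)_I=\sum_\alpha\chi_\alpha b_{(\alpha,I)}$. The wavefront set of $\chi_\alpha b_{(\alpha,I)}$ lies in $O_\alpha$ and avoids $O_\alpha\cap O_I$, so it avoids $O_I$. Hence $s$ maps $\check C^{k+1}$ to $\check C^k$. The usual computation shows that $s\delta+\delta s$ is the identity on $\check C^k$ for $k\geq1$, and that $s\delta$ is the identity on $\check C^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
For $0\leq k\leq d$, let $c^k$ be the family of the $c(\tau_I)$, where $I$ has length $k$. In particular, $c^0=z$. Lemma~\ref{lem:cones}.(3) shows that $c^k$ lies in $\cK_{j+k}(\check C^k)$. Lemmas~\ref{lem:cones}.(1) and \ref{lem:carrier} give
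\[
\partial c^k=\delta c^{k-1}\quad\text{for }1\leq k\leq d.
\]
When $I$ has length $d+1$, the chain $\sum_i(-1)^{i-1}\tau_{I_i}$ is a cycle of degree $d$, and hence a multiple of $[\fa]$. Therefore Lemma~\ref{lem:cones}.(2) gives $\delta c^d=0$.

By descending induction on $k$, we find $b^k$ in $\cK_{j+k+1}(\check C^k)$ such that
\[
\delta(c^k-\partial b^k)=0.
\]
Start with $b^d=0$. Given $b^k$ with $k\geq1$, Lemma~\ref{lem:cech} yields $b^{k-1}$ such that $c^k-\partial b^k=\delta b^{k-1}$. Applying $\partial$, which commutes with $\delta$, we get $\delta c^{k-1}=\delta\partial b^{k-1}$, as required. Finally, $\delta$ is injective on $\check C^0=C^\infty(Y)$, so $z=\partial b^0$ with $b^0$ smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Since $M$ commutes with $A$, an $M$-invariant $z$ in Theorem~\ref{thm:primitive} has an $M$-invariant primitive, obtained by averaging. Taking $j=0$ and using \eqref{eq:CS}, we see that $B(f,f)=0$ implies that $f$ is a coboundary. Conversely, $\Pi\partial_vg=0$ for every smooth $g$, by integrating in the direction $v$. For (I), subtract from a cocycle its mean, which is a constant cocycle, and apply Theorem~\ref{thm:primitive} with $1\leq j\leq d-1$.
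\end{proof}

\section{From compact orbits to variance: the fibres}\label{s:fibres}
In this section, we prove Theorem~\ref{thmB}. We express the integrals $D_\xi$ of Corollary~\ref{cor:integral} in terms of integrals over compact orbits, and then we express the variance in terms of the $D_\xi$.

\subsection{Rational orbits}\label{ss:rational}
Call $g$ in $G$ \emph{periodic} if the image of $gMA$ in $Y^\flat$ is compact. Periodic elements are dense in $G$ \cite[\S8]{Mos}, \cite{PrRa}. For periodic $g$, write each $\gamma$ in $\Gamma\cap gMAg^{-1}$ as
\[
\gamma=g\,m_\gamma\exp(t_\gamma)\,g^{-1},\qquad m_\gamma\in M,\quad t_\gamma\in\fa.
\]
Since $\Gamma$ is discrete and torsion-free, $\gamma\mapsto t_\gamma$ is an isomorphism onto a lattice in $\fa$.

Let $u$ be in $\bU(\Q)$. The group $U_\Z\rtimes\Gamma$ is commensurable with its conjugate by $u$, so $\gamma(u)$ lies in $U_\Z u$ for all $\gamma$ in a finite index subgroup of $\Gamma$. If such a $\gamma$ also lies in $gMAg^{-1}$, then $\exp t_\gamma$ fixes the image of $(u,g)$ in $X$. Hence the orbit of this point is compact. We call these orbits \emph{rational}. When $\bU=1$, every compact orbit is rational.

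We will use the following separation property.

\begin{lemma}\label{lem:separable}
Let $\Delta\cong\Z^d$ act by automorphisms on a lattice $\Xi$, and let $\xi$ be in $\Xi$. Then $\bigcap_{N\geq1}(\xi\Delta+N\Xi)=\xi\Delta$.
\end{lemma}
\begin{proof}
By a theorem of Remeslennikov \cite{Rem} and Formanek \cite{For}, two non-conjugate elements of a polycyclic group remain non-conjugate in some finite quotient. Apply this to $\Xi\rtimes\Delta$, in which the conjugacy class of $\xi$ is $\xi\Delta$. The kernel of any finite quotient contains $N\Xi$ for some $N$.
\end{proof}

\subsection{Vanishing of the integrals $D_\xi$}
In this subsection and the next, assume that $\bU\neq1$, and let $f$ in $C^\infty(X)$ have integral zero over every rational orbit.

\begin{prop}\label{prop:dual}\hfill
\begin{enumerate}
\item The constant term $f_0$ has integral zero over every rational orbit of the flow attached to $\bU/\mathbf W$.
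\item For every nonzero $\xi$ in $\Xi$, the function $D_\xi$ vanishes on $U\times G_\xi$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $u$ in $\bU(\Q)$ and a periodic $g$. Let $\Delta$ be a finite index subgroup of $\Gamma\cap gMAg^{-1}$ such that $\gamma(u)$ lies in $U_\Z u$ for all $\gamma$ in $\Delta$. The $M$-invariance of $f$ and \eqref{eq:transform} give
\begin{equation}\label{eq:shift}
f_\zeta(u,g\exp(t+t_\gamma))=f_\zeta(u,\gamma g\exp t)=f_{\zeta\gamma}(u,g\exp t)
\end{equation}
for all $\zeta$ in $\Xi$ and $\gamma$ in $\Delta$. Choose a bounded fundamental domain $\mathcal F\subseteq\fa$ for the lattice of the $t_\gamma$ with $\gamma$ in $\Delta$, and put
\[
J(\zeta)=\int_{\mathcal F}f_\zeta(u,g\exp t)\,dt.
\]
By \eqref{eq:decay}, the sum of the $|J(\zeta)|$ over $\Xi$ is finite.

Let $N$ be a positive integer, and write $\Delta_N$ for the kernel of the action of $\Delta$ on $W_\Z/NW_\Z$. For $w$ in $N^{-1}W_\Z$, the orbit of $(wu,g)$ is rational, and $t_\gamma$ is a period of it for every $\gamma$ in $\Delta_N$. Integrate $f$ over a fundamental domain for these periods, and expand in Fourier series. Using \eqref{eq:shift}, we get
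\[
\sum_{\gamma\in\Delta/\Delta_N}\ \sum_{\zeta\in\Xi}e(\zeta(w))\,J(\zeta\gamma)=0.
\]
Multiply by $e(-\xi(w))$ and average over $w$ in $N^{-1}W_\Z/W_\Z$. This retains exactly the terms with $\zeta\equiv\xi$ modulo $N\Xi$. As $\gamma$ varies, $\xi\gamma$ takes each of its values modulo $N\Xi$ equally often. Therefore
\[
\sum_{\zeta\in\xi\Delta+N\Xi}J(\zeta)=0.
\]
Now let $N$ run through the factorials. By Lemma~\ref{lem:separable} and absolute convergence, we obtain
\begin{equation}\label{eq:orbitsum}
\sum_{\zeta\in\xi\Delta}J(\zeta)=0.
\end{equation}

For $\xi=0$, this says that $J(0)=0$. Since $\bU(\Q)$ surjects onto $(\bU/\mathbf W)(\Q)$, part (1) follows.

Next, let $\xi$ be nonzero, and assume that $g$ lies in $G_\xi$. Lemma~\ref{lem:escape} shows that
\[
\|\xi\gamma g\|=\|\xi g\exp t_\gamma\|\geq\rho_\xi(g)e^{c|t_\gamma|},
\]
so the stabilizer of $\xi$ in $\Delta$ is finite and hence trivial. By \eqref{eq:shift}, the left hand side of \eqref{eq:orbitsum} therefore unfolds to $D_\xi(u,g)$. Thus $D_\xi$ vanishes on a dense subset of $U\times G_\xi$. It is continuous there by Corollary~\ref{cor:integral}, which proves part (2).
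\end{proof}

\subsection{Vanishing of the variance}
\begin{prop}\label{prop:fibrevariance}
We have $B(f-f_0,f-f_0)=0$.
\end{prop}
\begin{proof}
Choose a real $\phi$ in $C^\infty_c(G)$ with $\sum_{\gamma\in\Gamma}\phi(\gamma g)=1$. For nonzero $\xi$, define a smooth function on $Y$ by
\[
h_\xi(u,g)=\sum_{\gamma\in\Gamma}\phi(\gamma g)f_\xi(\gamma(u),\gamma g).
\]
The Fourier series of $f$ converges with all its derivatives on the compact set $(U_\Z\backslash U)\times\operatorname{supp}\phi$. Hence $\sum_{\xi\neq0}h_\xi$ converges to $f-f_0$ in $C^\infty(Y)$. Because $\Pi(f-f_0)$ is a distribution, it suffices to show that $B(f-f_0,h_\xi)=0$ for each $\xi$.

Unfolding the sum over $\Gamma$ and integrating over $W_\Z\backslash W$ gives
\[
\langle(f-f_0)^t,h_\xi\rangle=\int_G\int_{U_\Z\backslash U}\phi(g)\,f_\xi(u,g\exp t)\,\overline{f_\xi(u,g)}\,du\,dg.
\]
By Corollary~\ref{cor:integral} and Lemma~\ref{lem:escape}.(3), the integrand is absolutely integrable in $(t,u,g)$. Fubini's theorem then yields
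\[
B(f-f_0,h_\xi)=\int_{G_\xi}\int_{U_\Z\backslash U}\phi(g)\,D_\xi(u,g)\,\overline{f_\xi(u,g)}\,du\,dg,
\]
which vanishes by Proposition~\ref{prop:dual}.(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We prove the first assertion by induction on $\dim\bU$, assuming only that $f$ has integral zero over the rational orbits. There is nothing to prove when $\bU=1$. Otherwise, Proposition~\ref{prop:fibrevariance} and Theorem~\ref{thmC} show that $f-f_0$ is a coboundary. By Proposition~\ref{prop:dual}.(1), the inductive hypothesis applies to $f_0$, and $(f_0)^\flat=f^\flat$. This proves the first assertion, and it shows that (II) for $X^\flat$ implies (II) for $X$.

Conversely, assume (II) for $X$, and let $f$ in $C^\infty(X^\flat)$ have integral zero over every compact orbit. Compact orbits in $X$ cover compact orbits in $X^\flat$, so $f$ becomes a coboundary on $X$. Averaging over the fibres commutes with $A$, so $f$ is a coboundary on $X^\flat$.
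\end{proof}

\section{From compact orbits to variance: the base}\label{s:base}
In this section, we prove (II) for $X^\flat$ when $\Gamma$ is a congruence subgroup and $\bG$ satisfies the following condition:
\begin{itemize}
\item[$(\star)$] There is a morphism $\bL=\bL_1\times\dots\times\bL_d\to\bG$ over $\Q$ with finite kernel, where each $\bL_i$ is the restriction of scalars of the norm one group of a quaternion algebra over a totally real field, split at exactly one real place.
\end{itemize}
We first check that the groups of Theorem~\ref{thmA} satisfy $(\star)$. We then compute the variance on the closed orbits of $L$, and pass to the limit.

\subsection{Quaternionic subgroups}
\begin{lemma}\label{lem:star}
Assumption \textup{(2)} of Theorem~\ref{thmA} implies $(\star)$.
\end{lemma}
\begin{proof}
Write $v_0$ for the real place of $k$ at which $\bG'$ is noncompact. For a Hermitian form of signature $(p,d)$ at $v_0$, with $p\geq d$, choose an orthogonal basis. Pair each of the $d$ basis vectors that are negative at $v_0$ with its own positive one. The special unitary groups of the resulting $d$ planes give $(\star)$.

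In the remaining cases, $\bG'$ is an inner form, its Weyl group contains $-1$, and its centre is a product of at most two copies of $\mu_2$. We use a standard construction of tori split by a quadratic extension (cf.\ \cite{Wei}). Choose a totally imaginary quadratic extension $\ell/k$ in which none of the finitely many finite places where $\bG'$ is non-split decomposes. Inner forms over a $p$-adic field are classified by $H^2$ of the centre, and a quadratic field extension kills the $2$-torsion of the Brauer group. Hence $\bG'_\ell$ splits at every place of $\ell$. By the Hasse principle for adjoint groups \cite[Theorem 6.22]{PR}, it splits over $\ell$.

The Weil restriction to $k$ of the flag variety of $\bG'_\ell$ is a rational variety. So there is a Borel subgroup over $\ell$ that is opposite to its Galois conjugate. Their intersection is a maximal torus $\mathbf T$ over $k$ that splits over $\ell$. Conjugation acts on its roots through an element of the Weyl group that exchanges positive and negative roots, so it acts by $-1$. Consequently $\mathbf T(k_{v_0})$ is compact, and for every root $\beta$, the subgroup $\bG'_\beta$ generated by the root groups of $\pm\beta$ is defined over $k$. It is simply connected of type $\mathsf A_1$, so it is the norm one group of a quaternion algebra.

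In a real semisimple group with a compact Cartan subgroup, there is a set of strongly orthogonal noncompact roots whose cardinality is the real rank \cite{Sug}, \cite[Chapter VI]{Kna}. Let $\beta_1,\dots,\beta_d$ be such a set at $v_0$. The groups $\bG'_{\beta_i}$ commute. They are noncompact at $v_0$, and they are compact at the other real places because $\bG'$ is. Their restrictions of scalars give $(\star)$.
\end{proof}

For the rest of this section, assume $(\star)$, and assume that $\Gamma$ is a congruence subgroup. Each $L_i$ is the product of $\SL_2(\R)$ and a compact group. After conjugating $A$ and $M$, we may assume that $A$ is the image of the product of the positive diagonal subgroups of these copies of $\SL_2(\R)$. Write $M_i\subseteq L_i$ for the product of $\{\pm1\}$ and the compact factor. Its image is compact and centralizes $A$, so it lies in $M$.

Let $\gamma$ be in $\bG(\Q)$. The preimage of $\gamma^{-1}\Gamma\gamma$ in $\bL(\Q)$ contains a product $\prod_i\Gamma_i$ of torsion-free congruence subgroups. Since $\bL_i$ is anisotropic, $N_i=\Gamma_i\backslash L_i/M_i$ is the unit tangent bundle of a closed congruence hyperbolic surface. The map $l\mapsto\Gamma\gamma l$ induces an $A$-equivariant map
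\[
\iota_\gamma:N_1\times\dots\times N_d\to X^\flat,
\]
where $A$ acts on the source by the product of the geodesic flows. Write $\nu_\gamma$ for the $L$-invariant probability measure on the closed orbit $\Gamma\gamma L$ in $Y^\flat$.

\subsection{Products of surfaces}
In this subsection, fix $f$ in $C^\infty(X^\flat)$ with integral zero over every compact orbit, and write $F_\gamma=f\circ\iota_\gamma$. Write $P_i$ for the operator that averages over $N_i$, and put $Q=\prod_i(1-P_i)$. These are orthogonal projections that commute with the action of $\prod_i\SL_2(\R)$.

\begin{prop}\label{prop:product}
There exist $C,\eta>0$, independent of $\gamma$, such that
\begin{enumerate}
\item $|\langle(QF_\gamma)^t,QF_\gamma\rangle|\leq Ce^{-\eta|t|}$ for all $t$ in $\fa$,
\item $\int_\fa\langle(QF_\gamma)^t,QF_\gamma\rangle\,dt=0$,
\item $\int f\,d\nu_\gamma=0$.
\end{enumerate}
\end{prop}
\begin{proof}
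By the Jacquet--Langlands correspondence and the bound of Gelbart--Jacquet \cite{GJ}, the first nonzero Laplace eigenvalue of each of our surfaces is at least $3/16$; see \cite{Vig}. By \cite{CHH}, the matrix coefficients of unit $\operatorname{SO}(2)$-eigenvectors in every nontrivial irreducible constituent of $L^2(N_i)$ therefore decay exponentially along the geodesic flow, with absolute constants.

The image of $Q$ is a direct sum of tensor products of such constituents, and in each tensor product the characters of $\operatorname{SO}(2)^d$ occur with multiplicity at most one. Expand smooth functions $F$ and $h$ in these characters and apply Cauchy--Schwarz. This gives
\begin{equation}\label{eq:uniform}
|\langle(QF)^t,h\rangle|\leq C_0e^{-\eta|t|}\,\|\Theta F\|_{L^2}\|\Theta h\|_{L^2},\qquad\Theta=\prod_i(1-\Theta_i^2),
\end{equation}
where $\Theta_i$ generates the $i$-th rotation group, and $C_0$ and $\eta$ do not depend on $\gamma$. Since $\|\Theta F_\gamma\|_{L^2}$ is bounded in terms of the $C^{2d}$-norm of $f$ on $Y^\flat$, part (1) follows.

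Next, let $E_i$ be a distribution on $N_i$ that is invariant under the geodesic flow. We claim that
\begin{equation}\label{eq:tensor}
(E_1\otimes\dots\otimes E_d)(F_\gamma)=0.
\end{equation}
If every $E_i$ is the invariant measure on a closed orbit, this is our hypothesis on $f$, because a product of closed orbits maps onto a compact orbit. We replace these measures by arbitrary invariant distributions, one factor at a time. At the $i$-th step, pairing $F_\gamma$ with the distributions on the other factors gives a smooth function on $N_i$ with integral zero over every closed orbit. By the smooth Liv\v sic theorem \cite{LMM}, it is the derivative of a smooth function along the flow. So every invariant $E_i$ annihilates it, which proves the claim.

Taking each $E_i$ to be the invariant volume gives part (3). Now let $h_i$ be a smooth function on $N_i$, and take $E_i$ to be the integral over $\R$ of the translates of $(1-P_i)\overline{h_i}$ under the geodesic flow. Then \eqref{eq:tensor} says that
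\[
\int_\fa\langle(QF_\gamma)^t,h\rangle\,dt=0\quad\text{for }h=h_1\otimes\dots\otimes h_d.
\]
Such products span a dense subspace of the smooth functions, and the integral is continuous in $h$ by \eqref{eq:uniform}. Taking $h=QF_\gamma$ gives part (2).
\end{proof}

\subsection{Hecke translates}
The following lemma is due to Burger--Sarnak \cite{BS}. Its proof is short in the compact case, so we include it.

\begin{lemma}\label{lem:hecke}
There is a sequence of finite convex combinations $\mu_n=\sum_\gamma p_n(\gamma)\nu_\gamma$ that converges weakly to the invariant probability measure on $Y^\flat$.
\end{lemma}
\begin{proof}
For $\gamma$ in $\bG(\Q)$, let $(T_\gamma\varphi)(\Gamma g)$ be the average of $\varphi(\Gamma\gamma'g)$ over the cosets $\Gamma\gamma'$ in $\Gamma\gamma\Gamma$. Write $\mathcal T$ for the set of convex combinations of the $T_\gamma$. It is closed under composition, and its elements preserve integrals and commute with right translations.

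Let $\varphi$ be a continuous real function on $Y^\flat$. Then $\mathcal T\varphi$ is bounded and equicontinuous, so its uniform closure is compact and $\mathcal T$-stable. Choose $\psi$ in this closure with the smallest maximum. Suppose that $\psi$ is not constant. Since $\bG(\Q)$ is dense in $G$ and $Y^\flat$ is compact, there are finitely many $\gamma$ such that, at each point of $Y^\flat$, one of the $T_\gamma\psi$ is less than $\max\psi$. Their average has a smaller maximum than $\psi$, which is a contradiction. Hence $\psi$ is the constant $\int\varphi$.

Composing such operators treats finitely many $\varphi$ at once. So there are $T_n$ in $\mathcal T$ with $T_n\varphi\to\int\varphi$ uniformly for every continuous $\varphi$. The measure $\varphi\mapsto\int T_n\varphi\,d\nu_1$ is a convex combination of the $\nu_\gamma$, and we take it to be $\mu_n$.
\end{proof}

\begin{theorem}\label{thm:base}
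Assume $(\star)$, and assume that $\Gamma$ is a congruence subgroup. Then \textup{(II)} holds for $X^\flat$.
\end{theorem}
\begin{proof}
Let $f$ in $C^\infty(X^\flat)$ have integral zero over every compact orbit. Proposition~\ref{prop:product}.(3) and Lemma~\ref{lem:hecke} show that $f$ has mean zero. Put
\[
\kappa_n(t)=\sum_\gamma p_n(\gamma)\langle(QF_\gamma)^t,QF_\gamma\rangle.
\]
By Proposition~\ref{prop:product}, we have $|\kappa_n(t)|\leq Ce^{-\eta|t|}$ and $\int_\fa\kappa_n(t)\,dt=0$.

We claim that $\kappa_n(t)\to\langle f^t,f\rangle$ for every $t$. Since $\|F_\gamma-QF_\gamma\|\leq\sum_i\|P_iF_\gamma\|$, we have
\[
\Big|\kappa_n(t)-\int f^t\overline f\,d\mu_n\Big|\leq2\|f\|_\infty\sum_i\sum_\gamma p_n(\gamma)\|P_iF_\gamma\|.
\]
The integral on the left tends to $\langle f^t,f\rangle$, so it suffices to show that the right hand side tends to zero. Let $f_{i,R}$ be the average of $f$ over the time interval $[0,R]$ of the $i$-th one-parameter subgroup of $A$. Then $P_iF_\gamma=P_i(f_{i,R}\circ\iota_\gamma)$, so
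\[
\limsup_{n\to\infty}\sum_\gamma p_n(\gamma)\|P_iF_\gamma\|\leq\lim_{n\to\infty}\Big(\int|f_{i,R}|^2\,d\mu_n\Big)^{1/2}=\|f_{i,R}\|_{L^2(Y^\flat)}.
\]
This tends to zero as $R\to\infty$ by Proposition~\ref{prop:mixing}, which proves the claim.

Dominated convergence now gives $B(f,f)=0$. By Theorem~\ref{thmC} with $\bU=1$, the function $f$ is a coboundary.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thmA}]
Assertion (I) is part of Theorem~\ref{thmC}. Lemma~\ref{lem:star} and Theorem~\ref{thm:base} give (II) for $X^\flat$, and then Theorem~\ref{thmB} gives (II) for $X$. Finally, a smooth function annihilated by all the invariant measures on compact orbits is a coboundary, so it is annihilated by every invariant distribution. The density statement follows from the Hahn--Banach theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M.~Burger and P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. \textbf{106} (1991), 1--11.

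\bibitem{Cow} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979, 132--178.

\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem{For} E.~Formanek, \emph{Conjugate separability in polycyclic groups}, J. Algebra \textbf{42} (1976), 1--10.

\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem{GGHW} Y.~Guedes Bonthonneau, C.~Guillarmou, J.~Hilgert and T.~Weich, \emph{Ruelle--Taylor resonances of Anosov actions}, arXiv:2007.14275.

\bibitem{Gui} C.~Guillarmou, \emph{Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom. \textbf{105} (2017), 177--208.

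\bibitem{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{KK95} A.~Katok and S.~Katok, \emph{Higher cohomology for abelian groups of toral automorphisms}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 569--592.

\bibitem{KK05} A.~Katok and S.~Katok, \emph{Higher cohomology for abelian groups of toral automorphisms II. The partially hyperbolic case, and corrigendum}, Ergodic Theory Dynam. Systems \textbf{25} (2005), 1909--1917.

\bibitem{KS94} A.~Katok and R.~Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994), 131--156.

\bibitem{Kna} A.~Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{Liv} A.~N.~Liv\v sic, \emph{Cohomology of dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 1296--1320.

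\bibitem{LMM} R.~de la Llave, J.~M.~Marco and R.~Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. \textbf{123} (1986), 537--611.

\bibitem{Mos} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Stud. \textbf{78}, Princeton Univ. Press, 1973.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PrRa} G.~Prasad and M.~S.~Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. \textbf{96} (1972), 296--317.

\bibitem{Ram13a} F.~A.~Ram\'irez, \emph{Higher cohomology for Anosov actions on certain homogeneous spaces}, J. Anal. Math. \textbf{121} (2013), arXiv:1107.4689.

\bibitem{Ram13b} F.~A.~Ram\'irez, \emph{Invariant distributions and cohomology for geodesic flows and higher cohomology of higher-rank Anosov actions}, J. Funct. Anal. \textbf{265} (2013), arXiv:1210.0475.

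\bibitem{Rem} V.~N.~Remeslennikov, \emph{Conjugacy in polycyclic groups}, Algebra i Logika \textbf{8} (1969), 712--725.

\bibitem{Sug} M.~Sugiura, \emph{Conjugate classes of Cartan subalgebras in real semisimple Lie algebras}, J. Math. Soc. Japan \textbf{11} (1959), 374--434.

\bibitem{Vee} W.~A.~Veech, \emph{Periodic points and invariant pseudomeasures for toral endomorphisms}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 449--473.

\bibitem{Vig} M.-F.~Vign\'eras, \emph{Quelques remarques sur la conjecture $\lambda_1\geq\frac14$}, S\'eminaire de Th\'eorie des Nombres, Paris 1981--82, Progr. Math. \textbf{38}, Birkh\"auser, 1983, 321--343.

\bibitem{Wei} B.~Weisfeiler, \emph{Semisimple algebraic groups which are split over a quadratic extension}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 56--71.

\end{thebibliography}

\end{document}
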